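\documentclass[reqno,11pt]{amsart}
\usepackage{mathrsfs,amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\norm}[1]{\Vert#1\Vert}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Shoreline problem of the incompressible Euler equations]
{Well-Posedness and Shallow Water Limit for the Shoreline Problem of the Incompressible Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The motion of an ideal incompressible fluid under gravity over an emerging bottom is studied in two and three dimensions, with vorticity and without surface tension. Local existence and uniqueness with a moving shoreline are proved when the Taylor sign condition holds and the slope of the depth at the shoreline is below a universal constant. The estimates are uniform in the shallowness parameter. The nonlinear shallow water equations are then justified up to the shoreline, with a second order error, on every time interval on which their flow is smooth.
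\end{abstract}

\maketitle

\section{Introduction}

This paper deals with water in a basin with sloping beaches, where the free surface meets the bottom along a shoreline that advances and recedes. The velocity $v$ and the pressure $p$ obey the Euler equations
\begin{equation}\label{euler}
 v_t+v\cdot\D v+\D p=-\eps^{-1}e_n,\qquad \D\cdot v=0,
\end{equation}
in the unknown region
$$
 \mathscr D_t=\{x=(x',x^n):\ x'\in D_t,\ 0<x^n-\eps b(x')<\eps H(t,x')\}\subset\R^n,\qquad n=2\text{ or }3.
$$
Here $\D$ is the gradient, $e_n$ is the upward unit vector, and a prime denotes the first $n-1$ components of a vector. The function $b\in C^\infty(\R^{n-1})$ describes the bottom, $D_t$ is the wet region, and $\eps H$ is the depth, which vanishes on $\D D_t$. The number $\eps\in(0,1]$ is the ratio of the vertical to the horizontal scale. The choice $\eps=1$ gives the usual problem with unit gravity, and for small $\eps$ the unit of time is such that long waves have speed of order one. With $\mathscr S_t=\{x^n=\eps(b+H)\}$ and $N$ the outer normal, the boundary conditions are
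\begin{subequations}\label{bc}
\begin{align}
 &p=0\ \text{ on }\mathscr S_t,\label{bc1}\\
 &\D_t+v\cdot\D\ \text{ is tangent to }\textstyle\bigcup_t\{t\}\times\mathscr S_t,\label{bc2}\\
 &v\cdot N=0\ \text{ on }\{x^n=\eps b\}.\label{bc3}
\end{align}
\end{subequations}
Thus there is no surface tension, the surface is carried by the fluid, and the bottom is impermeable. Neither the position of the shoreline nor the contact angle is prescribed.

Let $D\subset\R^{n-1}$ be a bounded smooth domain, possibly with islands. Let $h\in C^\infty(\overline D)$ be positive in $D$, with $h=0$ and $\D h\ne0$ on $\D D$. The initial conditions are
\begin{equation}\label{ic}
 D_0=D,\qquad H|_{t=0}=h,\qquad v|_{t=0}=v_0,
\end{equation}
where $v_0$ is always assumed divergence free and tangent to the bottom. The initial contact angle is at most
$$
 \omega=\eps\max_{\D D}|\D h|.
$$
The data determine the initial pressure through an elliptic problem (see Lemma \ref{lem.jets}), and we impose the Taylor sign condition in the form
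\begin{equation}\label{taylor}
 -\eps\,\D_np\gs c_0>0\quad\text{on }\mathscr S_0 .
\end{equation}

When the free surface touches no wall, the local theory is well developed; see \cite{Wu1,Wu2,CL,L1,L2,CS1}. For an emerging bottom, de Poyferr\'e \cite{dP} proved \textit{a priori} estimates for contact angles below a dimensional constant and left existence to later work. That paper is the closest to ours. Existence is known in two dimensions with surface tension \cite{MW1,MW2}, for a surface meeting vertical walls at a right angle \cite{ABZ}, and for two-dimensional angled crests, at which the Taylor coefficient vanishes \cite{Wu3}. The model used in practice for the motion of a shoreline \cite{CG,Th} is the formal limit $\eps\to0$, the shallow water system
\begin{equation}\label{sw}
 H_t+\D\cdot(Hw)=0,\qquad w_t+w\cdot\D w+\D(H+b)=0 .
\end{equation}
For its own shoreline problem, see \cite{LM} and the theory of the physical vacuum \cite{CS2,JM}. The rigorous derivations of \eqref{sw} from \eqref{euler} in \cite{ASL,Ig,CaL} require the depth to be bounded away from zero; see also the survey \cite{La}. To our knowledge, neither local existence for \eqref{euler}--\eqref{taylor} in three dimensions, nor the validity of \eqref{sw} at a moving shoreline in any dimension, has been proved before.

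To state the results, we parametrize $\mathscr D_0$ by the cylinder $Q=D\times(0,1)$ and set
\begin{gather*}
 x_0(y,\sigma)=\big(y,\ \eps b(y)+\eps\sigma h(y)\big),\\
 \norm{v_0}_{(K)}=\norm{v_0\circ x_0}_{C^K(\overline Q)}+\norm{(\D_nv_0)\circ x_0}_{C^K(\overline Q)} .
\end{gather*}
A bound on this norm allows vorticity of order one. Let $x(t,y,\sigma)$ be the trajectory issuing from $x_0(y,\sigma)$. A solution is \emph{of class $C^k$} on $[0,T]$ if $x$, $(\eps h)^{-1}\D_\sigma x$ and $p(t,x)$ belong to $C^k([0,T]\times\overline Q)$, and its \emph{size} is the sum of these three norms.

\begin{theorem}\label{MAIN}
For every integer $k\gs100$ there are $K$ and $\omega_0>0$, depending only on $k$, with the following property. If $\omega\ls\omega_0$, $\norm{v_0}_{(K)}\ls R$ and \eqref{taylor} holds, then \eqref{euler}--\eqref{ic} has a unique solution of class $C^k$ on an interval $[0,T]$. The time $T>0$ and a bound for the size of the solution depend only on $k,D,h,b,R,c_0$, and not on $\eps$. The Taylor sign condition persists, and $\D H\ne0$ on $\D D_t$. Moreover, \eqref{taylor} holds automatically, with $c_0=1/2$, when $\eps$ is small in terms of $D,h,b,R$.
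\end{theorem}

In the second result we write $H^\eps$ for $H$ and $q^\eps=\eps^{-1}\int v'\,dx^n$ for the discharge. Depths and discharges are extended by zero to the dry region.

\begin{theorem}\label{LIMIT}
For every integer $k\gs100$ there is $K$ with the following property. Let $(H^0,w^0)$ solve \eqref{sw} on an interval $[0,T_*]$, with $H^0(0)=h$. Assume that its flow $X^0$ belongs to $C^K([0,T_*]\times\overline D)$ and embeds $\overline D$ for each $t$. Let $v_0^\eps$ be initial velocities such that $\norm{v_0^\eps}_{(K)}$ is bounded and
$$
 d_\eps=\Big\Vert\int_0^1(v_0^\eps)'\circ x_0\,d\sigma-w^0(0)\Big\Vert_{L^2(D)}\longrightarrow0\quad\text{as }\eps\to0 .
$$
Then for small $\eps$ the solution of \eqref{euler}--\eqref{ic} exists on all of $[0,T_*]$, and is of class $C^k$ with bounded size. The horizontal trajectories $x'$ converge to $X^0$ in $C^k([0,T_*]\times\overline Q)$, so that the shorelines converge in $C^k$, and
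\begin{equation}\label{rate}
 \sup_{0\ls t\ls T_*}\Big(\norm{H^\eps-H^0}_{L^2(\R^{n-1})}+\norm{q^\eps-H^0w^0}_{L^2(\R^{n-1})}\Big)\ls C(\eps^2+d_\eps).
\end{equation}
\end{theorem}

Any smooth $w_0=w^0(0)$ is attained with $d_\eps=0$ by
$v_0=\big(w_0,\ \eps w_0\cdot\D b-(x^n-\eps b)\,\D\cdot w_0\big)$.
For Thacker's oscillation \cite{Th}, where $b=|y|^2/2$, $h=(1-|y|^2)/2$ and $X^0=y+e_1\sin t$, the time $T_*$ is arbitrary. We stress that $\omega_0$ is small and that $K$ is much larger than $k$. We have not optimized these constants, and large contact angles are not covered.

Our starting point is the geometric energy method of Christodoulou and Lindblad \cite{CL}, as applied to elastodynamics by Hao and Wang \cite{HW}. One works with the metric induced by the flow and adds to the interior energy a surface integral weighted by the Taylor coefficient, so that the boundary terms cancel. Only tangential derivatives are estimated in this way, and the others come from the divergence and the curl. At a shoreline the last step fails, since the derivative across the shoreline is neither tangent to both walls nor determined pointwise by the divergence and the curl. The main new ingredient, Lemma \ref{lem.shore}, recovers it. After $\nu$ such derivatives, a gradient and a divergence free field are still orthogonal, up to lower order terms and a relative error $4\nu\omega$. This holds uniformly in $\eps$, and no elliptic theory for domains with edges is needed.

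Several other tools are borrowed. The use of Lie derivatives of divergence free fields within a Nash--Moser scheme is due to Lindblad \cite{L1,L2}, and a scheme uniform in the shallowness was used in \cite{ASL}. The good unknown and the anisotropic norms are as in \cite{Al}. Time derivatives are traded for space derivatives by Hardy's inequality, as in \cite{CS2,LM}. The iteration follows \cite{SR}, with an approximate inverse as in \cite{Ze}, and \eqref{rate} uses the relative energy of \cite{Da}.

Section \ref{sec.lag} transfers the problem to $Q$ and linearizes it. Section \ref{sec.tan} contains the tangential energy estimates, and Section \ref{sec.gen} the estimates of all other derivatives. Theorems \ref{MAIN} and \ref{LIMIT} are proved in Sections \ref{sec.exist} and \ref{sec.sw}. Elementary facts about the norms are collected in an appendix.

\section{Lagrangian Formulation on a Fixed Cylinder}\label{sec.lag}

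From now on a dot is the time derivative at fixed $(y,\sigma)$, $\D_i=\D/\D y^i$, repeated indices $i,j$ are summed from $1$ to $n-1$, and $\bar f=\int_0^1f\,d\sigma$. Put
\begin{gather*}
 \nb_i=\D_i,\qquad \nb_n=(\eps h)^{-1}\D_\sigma,\\
 \dv W=h^{-1}\D_i(hW^i)+\nb_nW^n,\qquad \curl_if=\nb_nf_i-h^{-1}\D_i(hf_n).
\end{gather*}
Then $\curl\nb u=0$. The unknown is $U=(X,\ell,\psi,\mu)$, where $X\in\R^{n-1}$ and $\psi\in\R$ depend on $(t,y)$, while $\ell\in\R^n$ and $\mu\in\R$ depend on $(t,y,\sigma)$. It defines
\begin{equation}\label{ansatz}
 x=\big(X,\eps b(X)\big)+\eps h\int_0^\sigma\ell,\qquad
 \phi=\psi+\eps h\int_0^\sigma\mu,\qquad
 z=\frac{x^n}{\eps}=b(X)+h\int_0^\sigma\ell^n .
\end{equation}
Thus $\nb_nx=\ell$, $\nb_n\phi=\mu$, and the face $\sigma=0$ is mapped into the bottom. Let $M$ be the matrix with columns $\nb_1x,\dots,\nb_nx$, let $M_0$ be the same matrix for $x_0$, and set
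$$
 \rho=\det M,\qquad p=\tfrac12|\dot x|^2-\dot\phi-z,\qquad \Upsilon=M_0^\top(v_0\circ x_0).
$$
We use Weber's form of the Euler equations, $\Phi(U)=0$, where
\begin{equation}\label{Phi}
\begin{gathered}
 \Phi_1=M^\top\dot x-\nb\phi-\Upsilon,\qquad \Phi_2=\rho-1,\qquad \Phi_3=-p|_{\sigma=1},\\
 \Phi_{4,i}=\curl_i\Phi_1=\dot\ell\cdot\D_ix-\D_i\dot x\cdot\ell-\curl_i\Upsilon .
\end{gathered}
\end{equation}
The redundant component $\Phi_4$ is included because $\curl$ is not bounded uniformly in $\eps$. Both $\Upsilon$ and
$\curl_i\Upsilon=(\D_nv_0)\circ x_0\cdot\D_ix_0-\D_i(v_0^n\circ x_0)$
are controlled by $\norm{v_0}_{(K)}$. As an expression in $U$, $\Upsilon$ and $\curl\Upsilon$, the map $\Phi$ contains no negative power of $\eps$ or $h$. Differentiation of $\Phi_1$ gives
\begin{equation}\label{mom}
 \dot\Phi_1=M^\top(\ddot x+\eps^{-1}e_n)+\nb p .
\end{equation}
Hence every solution of class $C^k$ yields a zero of $\Phi$ in $C^{k-1}$, with $\phi=\int_0^t(\frac12|\dot x|^2-p-z)$. The converse is as follows.

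\begin{lemma}\label{lem.back}
Let $U\in C^3$ satisfy $\Phi(U)=0$, $x(0)=x_0$ and $\phi(0)=0$. Suppose that every $x'(t,\cdot,\sigma)$ embeds $\overline D$, that $\ell^n\gs c>0$, and that $\eps|\ell'|$ is small in terms of $c$, $\norm{U}_{C^1}$ and $\sup|(\D_yx')^{-1}|$. Then $x$ is the flow of a solution of \eqref{euler}--\eqref{ic}, with $D_t=X(t,D)$ and $\D H\neq0$ on $\D D_t$.
\end{lemma}

\begin{proof}
The embeddings agree with $X$ on $\D D$, so they all have the image $\overline{D_t}$. Along a curve $x'=\text{const}$ we have $dy/d\sigma=-\eps h(\D_yx')^{-1}\ell'$, and therefore
$$
 \frac{d}{d\sigma}\big(z-b(x')\big)=h\big(\ell^n+O(\eps|\ell'|)\big)>0 .
$$
Along the same curve $d(\log h)/d\sigma$ is bounded. So $x(t,\cdot)$ maps $Q$ bijectively onto a region of the form $\mathscr D_t$, and $H\circ X$ is comparable to $h$. The equations follow from \eqref{Phi} and \eqref{mom}.
\end{proof}

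We next linearize $\Phi$ at an arbitrary $U$ with $\rho>0$. Let $\xi$ and $\delta\phi$ be the variations of $x$ and $\phi$ caused by $\delta U$, and define
\begin{equation}\label{good}
 W=\rho M^{-1}\xi,\qquad u=\delta\phi-\dot x\cdot\xi,\qquad W^\sharp=\eps^{-1}W^n|_{\sigma=1}.
\end{equation}
At $\sigma=0$, the vector $\xi$ is tangent to the bottom exactly when $W^n=0$. Introduce
\begin{equation}\label{coef}
\begin{gathered}
 G=\rho^{-1}M^\top M,\qquad B=M^\top\D_t(\rho^{-1}M)-\rho^{-1}\dot M^\top M,\\
 a=\rho^{-1}\ell\cdot(e_n+\eps\ddot x)\big|_{\sigma=1}.
\end{gathered}
\end{equation}
For a solution, $G$ is the induced metric and $a=-\eps\nb_np$ is the Taylor coefficient.

\begin{lemma}\label{lem.lin}
One has $\delta\Phi_1=G\dot W+BW-\nb u$, $\delta\Phi_2=\dv W$, and, at $\sigma=1$,
\begin{equation}\label{lin3}
 \delta\Phi_3=\dot u+aW^\sharp+\rho^{-1}(\dot\Phi_{1,i}+\D_i\Phi_3)W^i .
\end{equation}
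\end{lemma}

\begin{proof}
By \eqref{good}, $\delta\Phi_1=M^\top\dot\xi-\dot M^\top\xi-\nb u$, which is the first formula. By Piola's identity, the variation of $\det\D_{y,\sigma}x=\eps h\rho$ is $\D_i(\eps hW^i)+\D_\sigma W^n$, which is the second. Finally $\delta\Phi_3=\dot u+(\ddot x+\eps^{-1}e_n)\cdot\rho^{-1}MW$, and the coefficients of the $W^i$ are read from \eqref{mom}.
\end{proof}

The last term in \eqref{lin3} is a quadratic error in Newton's method. We are thus led to the linear problem
\begin{subequations}\label{L}
\begin{align}
 &G\dot W+BW-\nb u=f,\qquad \dv W=0&&\text{in }Q,\label{L1}\\
 &W^n|_{\sigma=0}=0,\qquad \dot u|_{\sigma=1}+aW^\sharp=g&&\text{in }D.\label{L2}
\end{align}
\end{subequations}
We study it for arbitrary coefficients with $G$ symmetric and, for some $c,\kappa>0$,
\begin{equation}\label{A}
 G\gs c,\qquad a\gs c,\qquad G_{nn}\ls\kappa,\qquad |V'|^2\ls\kappa\,GV\cdot V\quad(V\in\R^n).
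\end{equation}
For $G=M_0^\top M_0$ one can take $\kappa=1$.

It remains to fix the norms. Time runs over an interval $[-T_0,T]$, and a function is \emph{causal} if it vanishes for $t\ls0$. The letter $Z$ stands for $\D_t$ or for one of finitely many smooth vector fields on $\overline D$ that are tangent to $\D D$ and generate all such fields. We give each $Z$ the weight $1$, and each of $\D_i,\D_\sigma$ the weight $4$. Reordering a product changes it by operators of lower weight. Note that $h\D_i$ is a combination of the $Z$. Set
$$
 \langle V,W\rangle=\int_QV\cdot W\,h\,dy\,d\sigma,\qquad \norm{W}^2=\langle W,W\rangle .
$$
Let $\norm{f}_k$ be the sum, at a given time, of the norms $\norm{\cdot}$ of all derivatives of $f$ of weight at most $k$. Let $|f|_k$ be the sum of their $L^\infty$ norms in space and time. Given $\lambda\gs1$ and an integer $L\gs0$, put
\begin{equation}\label{bracket}
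 [f]_m=\max_{0\ls k\ls m+L}\lambda^{-(k-m)_+}|f|_k .
\end{equation}
Since $(k-m)_++(l-m)_+\ls(k+l-m)_+$, we have $[fg]_m\ls C[f]_m[g]_m$, and composition with a smooth function preserves bounds for $[\,\cdot\,]_m$. Constants may depend on $D,h,b,c,\kappa,T_0$, on the orders of differentiation, and on an upper bound for $T$. They never depend on $\eps$, on $\lambda$, or on a lower bound for $T$.

\section{The Tangential Energy Estimates}\label{sec.tan}

In this section $G,B,a,f,g$ are smooth up to the boundary, $f$ and $g$ are causal, and for some $m\gs4$,
\begin{equation}\label{normal}
 [G,B,a]_m\ls C_0,\qquad [f,g]_m\ls1 .
\end{equation}
For $0\ls k\ls m+L-4$ let $\Lambda_k=\lambda^{(k+4-m)_+}$. Then
\begin{equation}\label{Lam}
 \Lambda_0=1,\qquad \Lambda_k\Lambda_l\ls\Lambda_{k+l},\qquad |G,B,a,a^{-1},f,g|_{k+4}\ls C\Lambda_k .
\end{equation}
Define the tangential energy by
$$
 E_k(t)^2=\sum_{|\alpha|\ls k}\Big(\langle GZ^\alpha\dot W,Z^\alpha\dot W\rangle+\norm{Z^\alpha W}^2+\int_Da\,|Z^\alpha W^\sharp|^2dy\Big).
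$$

\begin{theorem}\label{thm.tan}
Under \eqref{A} and \eqref{normal}, problem \eqref{L} has a causal solution which is smooth for $y\in D$, $0\ls\sigma\ls1$, and satisfies $E_k\ls C\Lambda_k$ for $k\ls m+L-4$.
\end{theorem}

\begin{proof}
\emph{Step 1: The basic estimate.}
Call $\varphi$ a test function if $\varphi$ and $\nb\varphi$ are smooth on $\overline Q$. As $h$ vanishes on $\D D$, the Gauss formula has no lateral term:
\begin{equation}\label{gauss}
 \langle W,\nb\varphi\rangle+\langle\dv W,\varphi\rangle=\eps^{-1}\int_D\big(W^n\varphi\big)\Big|_{\sigma=0}^{\sigma=1}dy .
\end{equation}
Let $\K$ be the Hilbert space of fields $W$ with $\norm W<\infty$ for which there is $W^\sharp\in L^2(D)$, necessarily unique, such that $\langle W,\nb\varphi\rangle=\int_DW^\sharp\varphi|_{\sigma=1}\,dy$ for all test functions. This is the weak form of $\dv W=0$, $W^n|_{\sigma=0}=0$. We seek $u$ in the completion of the test functions for the norm $\norm{\nb u}+\norm{u|_{\sigma=1}}_{L^2(D)}$. Its elements are functions, because
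\begin{equation}\label{ufromY}
 u=u|_{\sigma=1}-\eps h\int_\sigma^1\nb_nu .
\end{equation}
By definition, the pairs $(\nb u,-u|_{\sigma=1})$ form the orthogonal complement of the pairs $(V,V^\sharp)$, $V\in\K$. For causal $W$ with values in $\K$, problem \eqref{L} is therefore equivalent to
\begin{equation}\label{weak}
 \big\langle\D_t(G\dot W+BW-f),V\big\rangle+\int_D(aW^\sharp-g)V^\sharp dy=0\qquad\text{for all }V\in\K .
\end{equation}
Take $V=\dot W$. The boundary term is the derivative of the surface energy up to lower order terms, and we find
$$
 \frac{d}{dt}\Big(E_0^2-2\int_DgW^\sharp dy\Big)\ls CE_0^2+CE_0\big(\norm{\dot f}+\norm{\dot g}_{L^2(D)}\big).
$$
Gronwall's inequality yields
\begin{equation}\label{basic}
 E_0(t)\ls C\int_0^t\big(\norm{\dot f}+\norm{\dot g}_{L^2(D)}\big)\,dt' .
\end{equation}
The same bound holds for the Galerkin approximations of \eqref{weak} in $\K$. The derivative $\dot W$ solves \eqref{weak} with the sources $\dot f-\dot G\dot W-\dot BW$ and $\dot g-\dot aW^\sharp$. So \eqref{basic} and Gronwall's inequality bound every time derivative of $W$ in $\K$ by $L^2$ norms of time derivatives of $f$ and $g$. In the limit we obtain a solution that is smooth in $t$ with values in $\K$.

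\emph{Step 2: Lie derivatives.}
Let $\LL_{\D_t}=\D_t$. For a spatial field $Z$ the function $Zh/h$ is smooth, and we set
$$
 (\LL_ZW)^i=ZW^i-W^j\D_jZ^i+\Big(\D_jZ^j+\frac{Zh}{h}\Big)W^i,\qquad (\LL_ZW)^n=ZW^n+(\D_jZ^j)W^n .
$$
This is the Lie derivative of the vector density $(hW',\eps^{-1}W^n)$, so it preserves the conditions $\dv W=0$ and $W^n|_{\sigma=0}=0$. Also
$$
 \nb_iZu=Z\nb_iu+(\D_iZ^j)\nb_ju,\qquad \nb_nZu=Z\nb_nu+\frac{Zh}h\nb_nu .
$$
Hence $W_\alpha=\LL_Z^\alpha W$ and $u_\alpha=Z^\alpha u$ solve \eqref{L} with new sources $f_\alpha,g_\alpha$. With smooth coefficients independent of $\eps$, the source $f_\alpha$ is a combination of
$$
 Z^\beta f,\quad (Z^\beta G)Z^\gamma\dot W,\quad (Z^\beta B)Z^\gamma W,
$$
and $g_\alpha$ is a combination of $Z^\beta g$ and $(Z^\beta a)Z^\gamma W^\sharp$. Here $|\beta|+|\gamma|\ls|\alpha|$ and $|\gamma|<|\alpha|$.

To justify this differentiation, pull the solution back by the flow of $Z$ at time $\tau$. The flow preserves $\overline D$ and multiplies $h$ by a smooth positive factor, so the result solves \eqref{L} with coefficients and sources changed by $O(\tau)$. By Step 1, the difference quotients and their time derivatives are bounded in $\K$. Thus $\LL_ZW$ is smooth in $t$ with values in $\K$. Since $|\gamma|<|\alpha|$, the argument applies to every $W_\alpha$ by induction.

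Now apply \eqref{basic} to $W_\alpha$ for $|\alpha|\ls k$. In $\dot f_\alpha$ and $\dot g_\alpha$ we have $|\beta|+|\gamma|\ls k+1$ and $|\gamma|\ls k$. By \eqref{Lam},
$$
 E_k(t)\ls C\int_0^t\Big(\Lambda_k+\sum_{l\ls k}\Lambda_{k-l}E_l\Big)dt' ,
$$
and $E_k\ls C\Lambda_k$ follows by induction.

\emph{Step 3: Smoothness away from the shoreline.}
For $y\in D$ the fields $Z$ span all directions in $(t,y)$. With $Y=\nb u$ we have
\begin{equation}\label{divcurl}
 \D_\sigma W^n=-\eps\,\D_i(hW^i),\qquad \D_\sigma Y_i=\eps\,\D_i(hY_n).
\end{equation}
The first $n-1$ components of $G\dot W+BW=Y+f$ form an ordinary differential equation in $t$ for $W'$, since the block $(G_{ij})$ is invertible. So $W^n$ and $Y'$, then $W'$, and then $Y_n$ gain one derivative in $\sigma$. This can be repeated indefinitely.
\end{proof}

\section{The General $k$-th Order Estimates}\label{sec.gen}

Fix a collar $\{h<r_0\}$ of $\D D$ in which $0<|\D h|\ls2\max_{\D D}|\D h|$. In it we use coordinates $(r,s)$, where $r=h$ and $s$ is a periodic variable on each component. For $n=2$, all terms involving $s$ are absent. Let $0\ls\chi(r)\ls1$ be a cutoff supported in the collar and equal to $1$ near $r=0$. For $0<\tau<1$ put
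$$
 \varpi=\chi(r)\frac{r^3}{(r+\tau)^2},\qquad \norm{f}_\varpi^2=\int_Q|f|^2\varpi\,dy\,d\sigma .
$$
As $\tau\to0$, the weight $\varpi$ increases to $\chi h$.

\begin{lemma}\label{lem.shore}
Let $\nu\gs1$. Let $V$ and $u$ be smooth for $y\in D$, $0\ls\sigma\ls1$, with $\dv V=0$ and $V^n|_{\sigma=0}=0$, and let $Y=\nb u$. With norms taken over the collar, set
$$
 \RR=\sum_{l<\nu}\ \sum_{l_1+l_2\ls2}\norm{(r\D_r)^{l_1}\D_s^{l_2}\D_r^l(V,Y)}
 +\norm{V^\sharp}_{L^2(dy)}+\sum_{l\ls\nu}\norm{\D_r^lV^\sharp},
$$
where the terms with $V^\sharp$ may be omitted if $u|_{\sigma=1}=0$. If $\RR<\infty$, then $\hat V=\D_r^\nu V$ and $\hat Y=\D_r^\nu Y$ satisfy
\begin{equation}\label{shore}
 \Big|\int_Q\hat Y\cdot\hat V\,\varpi\,dy\,d\sigma\Big|\ls4\nu\omega\,\norm{\hat Y_n}_\varpi\norm{\hat V'}_\varpi+C\RR\big(\norm{\hat Y}_\varpi+\norm{\hat V}_\varpi+\RR\big),
\end{equation}
with $C$ independent of $\tau$ and $\eps$.
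\end{lemma}

\begin{proof}
Since $\varpi\ls r^3/\tau^2$, the fields $\hat V$, $\hat Y$, $r\D_r\hat V$ and $r\D_r\hat Y$ have finite norm $\norm{\cdot}_\varpi$. Call a term \emph{harmless} if its integral is bounded by the last term of \eqref{shore}.

Write $dy=\jmath\,dr\,ds$, and let $P^r,P^s,P^n$ be the components of $\jmath V$ in the new coordinates. Thus $P^r=\jmath\,\D h\cdot V'$, and
\begin{equation}\label{divP}
 \D_\sigma P^n=-\eps\,\D_r(rP^r)-\eps\,r\D_sP^s .
\end{equation}
Let $\hat P=\D_r^\nu P$. The change of components is smooth and independent of $\eps$. Hence, up to harmless terms, $\jmath\,\hat Y\cdot\hat V$ equals
$$
 (\D_r^{\nu+1}u)\hat P^r+(\D_s\D_r^\nu u)\hat P^s+\hat Y_n\hat P^n .
$$
The middle term is harmless, because $\D_ru$ is a smooth combination of the $Y_i$.

Let $u_*=0$ if $u|_{\sigma=1}=0$, and $u_*=\bar u$ otherwise. Define
$A=\D_r^\nu\big((u-u_*)/(\eps r)\big)$.
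Then $\D_\sigma A=\hat Y_n$, and $A$ either vanishes at $\sigma=1$ or has mean zero. Therefore
\begin{equation}\label{Abound}
 \sup_\sigma|A|\ls\norm{\hat Y_n}_{L^2(0,1)},
\end{equation}
and the same holds with $r\D_r$ applied to $A$ and $\hat Y_n$. By Leibniz's rule and \eqref{divP},
\begin{align*}
 \D_r^{\nu+1}u&=\D_r^{\nu+1}u_*+\eps(r\D_r+\nu+1)A,\\
 \D_\sigma\hat P^n&=-\eps(r\D_r+\nu+1)\hat P^r-\eps(r\D_r+\nu)\D_s\D_r^{\nu-1}P^s .
\end{align*}
Integrating $\hat Y_n\hat P^n=(\D_\sigma A)\hat P^n$ by parts in $\sigma$, we obtain
\begin{equation}\label{key}
\begin{split}
 \int_0^1\big((\D_r^{\nu+1}u)\hat P^r+\hat Y_n\hat P^n\big)d\sigma
 ={}&\eps(r\D_r+2\nu+2)\int_0^1A\hat P^rd\sigma\\
 &+\eps\int_0^1A\,(r\D_r+\nu)\D_s\D_r^{\nu-1}P^sd\sigma\\
 &+\eps A|_{\sigma=1}\,\D_r^\nu(\jmath V^\sharp)+(\D_r^{\nu+1}u_*)\,\D_r^\nu\bar P^r .
\end{split}
\end{equation}
We integrate this against $\varpi\,dr\,ds$ and treat the four terms on the right.

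In the first term we integrate by parts in $r$. There is no contribution from $r=0$, since $r\varpi A\hat P^r$ and its derivative in $\log r$ are integrable with respect to $\log r$. The weight $\varpi$ is replaced by $(2\nu+1)\varpi-r\D_r\varpi$. The part with $\D_r\chi$ is supported away from $r=0$ and is harmless. The rest is
$$
 \Big(2\nu-2+\frac{2r}{r+\tau}\Big)\varpi,
$$
which lies between $0$ and $2\nu\varpi$. Up to a harmless error we may replace $\hat P^r$ by $\jmath\,\D h\cdot\hat V'$. As $\eps|\D h|\ls2\omega$, \eqref{Abound} gives the first term on the right of \eqref{shore}.

The second term in \eqref{key} is harmless by \eqref{Abound}. The last two vanish if $u|_{\sigma=1}=0$. Otherwise the third is harmless by \eqref{Abound}. For the fourth, integrate \eqref{divP} in $\sigma$:
$$
 \D_r(r\bar P^r)=\Theta,\qquad \Theta=-\jmath V^\sharp-r\D_s\bar P^s\in L^2(dr\,ds).
$$
Hence $\bar P^r=\int_0^1\Theta(\vartheta r,s)\,d\vartheta+c_1(s)/r$. Both $\bar P^r$ and the integral belong to $L^2(r\,dr\,ds)$, while $1/r$ does not, so $c_1=0$. By Minkowski's inequality,
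$$
 \norm{\D_r^\nu\bar P^r}_{L^2(r\,dr\,ds)}\ls\int_0^1\vartheta^{\nu-1}d\vartheta\ \norm{\D_r^\nu\Theta}_{L^2(r\,dr\,ds)}\ls C\RR .
$$
Since $\norm{\D_r^{\nu+1}\bar u}_\varpi\ls C(\norm{\hat Y}_\varpi+\RR)$, the fourth term is harmless too.
\end{proof}

\begin{theorem}\label{thm.lin}
Let $m\gs36$. Assume \eqref{A}, $[G,B,a]_m\ls C_0$, and
\begin{equation}\label{small}
 2\kappa(m+L)\,\omega\ls1 .
\end{equation}
For causal $f,g$, problem \eqref{L} has a causal solution with
\begin{equation}\label{tame}
 [W,u,\nb u]_{m-20}\ls C[f,g]_m .
\end{equation}
It is the only causal solution for which $W$, $u$ and $\nb u$ are $C^2$ up to the boundary.
\end{theorem}

\begin{proof}
Uniqueness follows from \eqref{gauss} and the computation leading to \eqref{basic}. By Lemma \ref{lem.smooth} and weak limits, it is enough to treat smooth coefficients and sources; the argument leaves room for the small change of $c$ and $\kappa$. We may assume \eqref{normal}. Take the solution of Theorem \ref{thm.tan} and put $Y=\nb u$. We show by induction on $k\ls m+L-4$ that
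\begin{equation}\label{claim}
 \norm{W}_k+\norm{\dot W}_k+\norm{Y}_k\ls C\Lambda_k .
\end{equation}
Write $O(\Lambda_k)$ for any function with $\norm{\cdot}\ls C\Lambda_k$. If $\mathcal D$ is a derivative of weight $k$, then \eqref{L1}, \eqref{Lam} and the induction hypothesis give
\begin{equation}\label{top}
 \mathcal DY=G\,\mathcal D\dot W+B\,\mathcal DW+O(\Lambda_k).
\end{equation}
So it suffices to estimate $\mathcal D\dot W$. Modulo operators of lower weight, there are three types of $\mathcal D$.

\emph{Step 1: $\mathcal D=Z^\alpha$.} This is Theorem \ref{thm.tan}.

\emph{Step 2: $\mathcal D=\chi\D_r^\nu Z^\alpha$, with $\nu\gs1$ and $4\nu+|\alpha|=k$.}
We apply Lemma \ref{lem.shore} to $V=\dot W_\alpha$ and $u_\alpha$, and first check that $\RR\ls C\Lambda_k$. The first sum in $\RR$ involves derivatives of $\dot W$ and $Y$ of weight at most $k-2$. The term $\norm{V^\sharp}_{L^2}$ is bounded by $CE_{|\alpha|+1}$. For the last sum we use
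$$
 W^\sharp=a^{-1}\big(g-\dot u|_{\sigma=1}\big).
$$
The part with $g$ is $O(\Lambda_k)$. The other part of $\D_r^lV^\sharp$ is a sum of products of a derivative of $a^{-1}$ of weight $k_1$ and a derivative of $\dot u|_{\sigma=1}$ of weight $k_2$, with $k_1+k_2\ls k+1$.

If the second factor contains no $\D_r$, then $k_2\ls|\alpha|+1\ls k-3$. That factor is then $O(\Lambda_{k_2})$ by \eqref{L2} and Theorem \ref{thm.tan}. If it contains $\D_r$, we use the identity
$$
 \D_iu|_{\sigma=1}=\bar Y_i+\eps\,\D_i\Big(h\int_0^1\sigma Y_n\,d\sigma\Big).
$$
Since $\D_t$ and $h\D_i$ have weight $1$, the factor is bounded by $C\norm{Y}_{k_2-2}$, and $k_2-2\ls k-1$. In both cases the product is $O(\Lambda_k)$ by \eqref{Lam}.

Let $\hat W=\D_r^\nu W_\alpha$, so that $\hat V=\D_t\hat W$. As in \eqref{top}, $\hat Y=G\hat V+B\hat W+O(\Lambda_k)$ in the collar. By \eqref{A}, both $|(G\hat V)_n|^2$ and $|\hat V'|^2$ are at most $\kappa\,G\hat V\cdot\hat V$. For the finite quantity $I^2=\int_QG\hat V\cdot\hat V\varpi\,dy\,d\sigma$, inequality \eqref{shore} therefore gives
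$$
 I^2\ls4\nu\omega\kappa\,I^2+C\big(\norm{\hat W}_\varpi+\Lambda_k\big)\big(I+\Lambda_k\big).
$$
By \eqref{small}, $4\nu\omega\kappa\ls1/2$. Hence
$$
 \norm{\D_t\hat W}_\varpi\ls C\big(\norm{\hat W}_\varpi+\Lambda_k\big).
$$
We apply Gronwall's inequality and let $\tau\to0$.

\emph{Step 3: $\mathcal D$ contains $\D_\sigma$.}
By \eqref{divcurl}, $\mathcal DW^n$, $\mathcal D\dot W^n$ and $\mathcal DY'$ are combinations of derivatives of $W,\dot W,Y$ of weight at most $k-3$. The first $n-1$ components of \eqref{top} are then an ordinary differential equation for $\mathcal DW'$, with bounded coefficients and source $O(\Lambda_k)$. Solving it at each $(y,\sigma)$ completes the proof of \eqref{claim}.

By \eqref{embed}, we conclude that $[W,Y]_{m-16}\ls C$. The bound for $u$ follows from $W^\sharp=-\D_i(h\bar W^i)$, \eqref{L2} and \eqref{ufromY}.
\end{proof}

We also need a stationary version, in which nothing depends on $t$.

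\begin{lemma}\label{lem.static}
Let $G=M_0^\top M_0$, $m\gs36$ and $2m\omega\ls1$. The problem
$$
 GW-\nb u=f,\qquad \dv W=0,\qquad W^n|_{\sigma=0}=0,\qquad u|_{\sigma=1}=g
$$
has a solution with $|W,u,\nb u|_{m-20}\ls C|f,g|_m$. It is unique among solutions for which $W,u,\nb u\in C^1(\overline Q)$.
\end{lemma}

\begin{proof}
Uniqueness follows from \eqref{gauss}. Subtracting $g(y)$ from $u$, we may assume that $g=0$, with $f$ smooth and controlled in $|\cdot|_{m-4}$. Apply the Lax--Milgram lemma to $\langle G^{-1}(\nb u+f),\nb\varphi\rangle=0$, in the closure of the test functions vanishing at $\sigma=1$. This gives a solution with $\norm W+\norm{\nb u}\ls C\norm f$.

The Lie derivatives of Section \ref{sec.tan} preserve the problem, and their sources contain only tangential derivatives of $W$ of lower order. So all tangential derivatives are bounded by induction. Steps 2 and 3 of the last proof now apply with $V=W_\alpha$, $B=0$ and $\kappa=1$. Here $u_\alpha|_{\sigma=1}=0$, so $\RR$ contains no term with $V^\sharp$, and no integration in time is needed. We obtain $\norm{W}_{m-4}+\norm{\nb u}_{m-4}\ls C|f|_{m-4}$, and finish with \eqref{embed} and \eqref{ufromY}.
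\end{proof}

\section{Local Existence and Uniqueness}\label{sec.exist}

In this section $m\gs48$ and $L$ are multiples of $4$. We say that $U$ is \emph{$(c,\kappa)$-admissible} if $\rho\gs c$ and the coefficients \eqref{coef} satisfy \eqref{A}. We write $\Psi(U)$ for the function equal to $\Phi(U)$ when $t>0$ and to $0$ when $t\ls0$.

\begin{lemma}\label{lem.inv}
Let $U$ be $(c,\kappa)$-admissible with $[U]_m\ls C_0$, and assume \eqref{small}. For every causal $F=(F_1,\dots,F_4)$ with $F_4=\curl F_1$ there is a causal $\delta U$, independent of $\lambda$ and $L$, such that
\begin{equation}\label{inv}
 [\delta U]_{m-40}\ls C[F]_{m-8},\qquad |\Phi'(U)\delta U-F|_0\ls C|\Psi(U)|_4\,|F|_{m-8}.
\end{equation}
If $\Psi(U)=0$, it is the only causal $C^3$ solution of $\Phi'(U)\delta U=F$.
\end{lemma}

\begin{proof}
By \eqref{coef}, $[G,B,a]_{m-8}\ls C$. The field $W_*=(0,\eps h\int_0^\sigma F_2)$ has divergence $F_2$, and $W_*^\sharp=h\bar F_2$. Solve \eqref{L} with
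$$
 f=F_1-G\dot W_*-BW_*,\qquad g=F_3-ah\bar F_2,
$$
and add $W_*$ to the resulting field. Theorem \ref{thm.lin}, with $m-12$ in place of $m$, gives $[W,u,\nb u]_{m-32}\ls C[F]_{m-8}$. Define $\xi$ and $\delta\phi$ by \eqref{good}. By Lemma \ref{lem.lin}, for $y\in D$ we have $\delta\Phi_1=F_1$ and $\delta\Phi_2=F_2$, and hence $\delta\Phi_4=F_4$.

We must check that these variations have the form \eqref{ansatz}, that is, we must bound $\delta\ell=\nb_n\xi$. Let $\mathcal C^1,\dots,\mathcal C^n$ be the columns of the cofactor matrix of $M$. The equations $\delta\Phi_4=F_4$ and $\delta\Phi_2=F_2$ read
\begin{equation}\label{ell}
\begin{split}
 \D_ix\cdot\D_t\delta\ell-\D_i\dot x\cdot\delta\ell&=F_{4,i}+\D_i\dot\xi\cdot\ell-\dot\ell\cdot\D_i\xi,\\
 \mathcal C^n\cdot\delta\ell&=F_2-\mathcal C^i\cdot\D_i\xi .
\end{split}
\end{equation}
The vectors $\D_1x,\dots,\D_{n-1}x,\mathcal C^n$ have determinant $|\mathcal C^n|^2\gs\rho^2/|\ell|^2$. After the second line is differentiated in $t$, \eqref{ell} is a linear ordinary differential equation for the causal function $\delta\ell$. Gronwall's inequality and induction on the weight give $[\delta\ell]_{m-40}\ls C[F]_{m-8}$. We set
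$$
 \delta X=\xi'|_{\sigma=0},\qquad \delta\psi=\delta\phi|_{\sigma=0},\qquad \delta\mu=\nb_nu+\dot\ell\cdot\xi+\dot x\cdot\delta\ell .
$$
Since $W^n|_{\sigma=0}=0$, this $\delta U$ induces exactly $\xi$ and $\delta\phi$. It obeys the first bound in \eqref{inv}. The second follows from \eqref{lin3} and the estimate of $W$ with $L=0$. The last assertion follows from the uniqueness in Theorem \ref{thm.lin}.
\end{proof}

\begin{lemma}\label{lem.NM}
For each $m$ there is $L=L(m)$ with the following property. Let $U_0$ be $(c,\kappa)$-admissible, and suppose that
$$
 |U_0,\Upsilon,\curl\Upsilon|_{m+L}\ls C_0,\qquad 4\kappa(m+L)\omega\ls1,
$$
and that $\D_t^l\Phi(U_0)=0$ at $t=0$ for $l<m+L-8$. For every $\eta>0$ there is $\eta_1>0$, depending only on $\eta$, $C_0$ and the constants listed after \eqref{bracket}, such that if $|\Psi(U_0)|_0\ls\eta_1$, then $\Psi(U)=0$ for some $U$ with $U-U_0$ causal and $|U-U_0|_m\ls\eta$.
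\end{lemma}

\begin{proof}
We may take $\eta\ls1$ so small that $|U-U_0|_m\ls\eta$ makes $U$ $(c/2,2\kappa)$-admissible. Let $\theta_0$ be large, $\theta_{l+1}=\theta_l^{3/2}$ and $\eta_1=\theta_0^{-1}$. With the operators of Lemma \ref{lem.smooth}, define
$$
 U_{l+1}=U_l+S_{\theta_l}\delta U_l,
$$
where $\delta U_l$ is given by Lemma \ref{lem.inv} at $U_l$ with $F=-\Psi(U_l)$. The corrections are smooth and causal, so $\Phi(U_l)$ vanishes at $t=0$ to the same order as $\Phi(U_0)$. We claim that
\begin{equation}\label{ind}
 |U_l-U_0|_m\ls\eta,\qquad |U_l|_{m+L}\ls\theta_l^{82},\qquad |\Psi(U_l)|_0\ls\theta_l^{-1}.
\end{equation}
This holds for $l=0$. Assume it up to $l$, and write $\theta=\theta_l$ and $\lambda=\theta^{82/L}$. Lemma \ref{lem.interp} gives $[U_l]_m\ls C$. Thus $[\Psi(U_l)]_{m-8}\ls C$ and $[\delta U_l]_{m-40}\ls C$. In particular,
$$
 |\Psi(U_l)|_{m+L-8}+|\delta U_l|_{m+L-40}\ls C\theta^{82}.
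$$
Take $L$ large in terms of $m$. Interpolation gives $|\Psi(U_l)|_m\ls C\theta^{-7/8}$, so $|\delta U_l|_0\ls C\theta^{-7/8}$ by \eqref{inv} with $L=0$. A second interpolation and Lemma \ref{lem.smooth} give
$$
 |S_\theta\delta U_l|_m\ls C\theta^{-4/5},\qquad |(1-S_\theta)\delta U_l|_8\ls C\theta^{-2},\qquad |U_{l+1}|_{m+L}\ls C\theta^{122}.
$$
By Taylor's formula and \eqref{inv},
$$
 |\Psi(U_{l+1})|_0\ls C\big(|\Psi(U_l)|_m^2+|(1-S_\theta)\delta U_l|_8+|S_\theta\delta U_l|_8^2\big)\ls C\theta^{-8/5}.
$$
The constants do not depend on $l$ or $\theta_0$. Since $\theta_{l+1}^{82}=\theta^{123}$, $\theta_{l+1}^{-1}=\theta^{-3/2}$, and $\sum_l\theta_l^{-4/5}\to0$ as $\theta_0\to\infty$, we recover \eqref{ind} for $l+1$ if $\theta_0$ is large. The sequence $U_l$ converges in $|\cdot|_m$ to the required $U$.
\end{proof}

The next lemma supplies the first approximation. It shows that the data need satisfy no compatibility condition at the shoreline.

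\begin{lemma}\label{lem.jets}
For every integer $J\gs2$ there are $K$ and $\omega_0>0$, depending only on $J$, with the following property. If $\omega\ls\omega_0$ and $\norm{v_0}_{(K)}\ls R$, there is a polynomial $U_0$ in $t$, with coefficients bounded in $C^J(\overline Q)$ uniformly in $\eps$, such that at $t=0$
$$
 x=x_0,\qquad \dot x=v_0\circ x_0,\qquad \phi=0,\qquad \D_t^l\Phi(U_0)=0\quad(l\ls J).
$$
Moreover, two solutions of class $C^k$ with the same data have the same $\D_t^lU|_{t=0}$ for $l\ls k-3$.
\end{lemma}

\begin{proof}
Start from
$$
 X=y+t\,(v_0'\circ x_0)|_{\sigma=0},\qquad \ell=e_n+t\,(\D_nv_0)\circ x_0,\qquad \psi=\mu=0 .
$$
As $v_0$ is tangent to the bottom, $x=x_0+t\,v_0\circ x_0+O(t^2)$. As it is divergence free, the relations
\begin{equation}\label{order}
 \Phi_1,\Phi_4=O(t^l),\qquad \Phi_2=O(t^{l+1}),\qquad \Phi_3=O(t^{l-1})
\end{equation}
hold for $l=1$. Suppose that they hold for $l$. Add $t^{l+1}(\delta X,\delta\ell)/(l+1)!$ to $(X,\ell)$ and $t^l(\delta\psi,\delta\mu)/l!$ to $(\psi,\mu)$. Let $\xi=M_0W$ and $u$ be the resulting changes of $\D_t^{l+1}x(0)$ and $\D_t^l\phi(0)$. Then \eqref{order} holds for $l+1$ if and only if, at $t=0$,
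$$
 M_0^\top M_0W-\nb u=-\D_t^l\Phi_1,\qquad \dv W=-\D_t^{l+1}\Phi_2,\qquad u|_{\sigma=1}=-\D_t^{l-1}\Phi_3,
$$
with $W^n|_{\sigma=0}=0$. We remove the divergence by a vertical field, as in Lemma \ref{lem.inv}, and solve by Lemma \ref{lem.static}. As in \eqref{ell}, $\delta\ell=\nb_n\xi$ is bounded through the invertible algebraic system
$$
 \D_ix_0\cdot\delta\ell=\D_i\xi^n-\D_t^l\Phi_{4,i},\qquad \mathcal C^n\cdot\delta\ell=-\mathcal C^i\cdot\D_i\xi-\D_t^{l+1}\Phi_2 ,
$$
and $\delta\mu=\nb_nu$. Each step loses a fixed number of derivatives, and $J+1$ steps suffice. This determines $K$ and $\omega_0$.

For two solutions, the difference of the first pair $(\D_t^{l+1}x,\D_t^l\phi)|_{t=0}$ that does not agree would solve the homogeneous problem of Lemma \ref{lem.static}. It is therefore zero.
\end{proof}

The step $l=1$ is the elliptic problem for the initial pressure. By \eqref{mom} and \eqref{coef},
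\begin{equation}\label{a0}
 a|_{t=0}=-\eps\,\D_np=1+\eps\,\ddot x^n\quad\text{on }\mathscr S_0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{MAIN}]
\emph{Step 1: Existence.}
Let $m=4k+8$ and $L=L(m)$, and take $U_0$ from Lemma \ref{lem.jets} with $J=m+L$. Decrease $\omega_0$ so that $8(m+L)\omega_0\ls1$. By \eqref{taylor} and \eqref{a0}, $U_0$ is $(c,2)$-admissible on an interval $[-T_0,T_0]$, with $c$ and $T_0$ independent of $\eps$. On $[-T_0,T]$, with $T\ls T_0$, we have $|\Psi(U_0)|_0\ls CT$. For small $T$, Lemma \ref{lem.NM} gives a zero of $\Phi$ on $[0,T]$ that is admissible and bounded in $C^{k+1}$. Since $x'=y+O(t)$ in $C^1$ and $\ell=e_n+O(t)$, Lemma \ref{lem.back} applies after a further reduction of $T$. The last assertion of the theorem follows from \eqref{a0}, because $\ddot x(0)$ is bounded uniformly in $\eps$.

\emph{Step 2: Uniqueness.}
Let $\tilde U$ come from another solution of class $C^k$. By Lemma \ref{lem.jets}, $\Delta=\tilde U-U$, extended by zero to $t<0$, is of class $C^{97}$. The function $F=\Phi'(U)\Delta$ satisfies $F_4=\curl F_1$, and $|F|_{40}\ls C|\Delta|_{48}^2$ by Taylor's formula. Lemma \ref{lem.inv}, with $m=48$ and $L=0$, and Lemma \ref{lem.interp} give
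$$
 |\Delta|_0\ls C|\Delta|_{48}^2\ls C|\Delta|_0\,|\Delta|_{96}
$$
on every interval $[-T_0,t]$, with $C$ independent of $t\ls T$. If $\Delta$ vanishes up to a time $t_1\in[0,T)$, then $|\Delta|_{96}\to0$ as $t$ decreases to $t_1$, so $\Delta$ vanishes a little longer. Hence $\Delta=0$.
\end{proof}

\section{Justification of the Shallow Water Equations}\label{sec.sw}

For a family of embeddings $X(t,\cdot)$ of $\overline D$, write
$$
 H[X]=\frac{h}{\det\D X}\circ X^{-1},\qquad w[X]=\dot X\circ X^{-1}.
$$
These functions satisfy the first equation in \eqref{sw}, and $(H^0,w^0)=(H[X^0],w[X^0])$.

Extend $w^0$ to $[0,T_*]\times\R^{n-1}$ with bounded $C^2$ norm. Since $H^0$ vanishes simply at the shoreline, it is the positive part of a function $\check H$ with bounded $C^2$ norm whose negative part $\check H_-$ is comparable to the distance to the wet region, truncated at $1$. The errors
$$
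 r_1=w^0_t+w^0\cdot\D w^0+\D(\check H+b),\qquad r_2=\check H_t+\D\cdot(\check Hw^0)
$$
vanish in the wet region, so $|r_1|+|r_2|\ls C\check H_-$ on bounded sets.

\begin{lemma}\label{lem.rel}
Let $X\in C^3([0,T]\times\overline D)$, $T\ls T_*$, be a family of embeddings into a fixed ball, with $X(0,y)=y$. Put $H=H[X]$, $w=w[X]$ and $f=w_t+w\cdot\D w+\D(H+b)$. Then
$$
 \norm{H-H^0}_{L^2}+\norm{H^{1/2}(w-w^0)}_{L^2}\ls C\big(\sup|f|+\norm{w(0)-w^0(0)}_{L^2(D)}\big).
$$
In particular, $X=X^0$ if the right side vanishes.
\end{lemma}

\begin{proof}
Let
$$
 e=\tfrac12H^2-H\check H+\tfrac12(H^0)^2=\tfrac12(H-H^0)^2+H\check H_- .
$$
The continuity equation gives
\begin{align*}
 \frac{d}{dt}\int\tfrac12H|w-w^0|^2&=\int H(w-w^0)\cdot\big(f-r_1-\D(H-\check H)-(w-w^0)\cdot\D w^0\big),\\
 \frac{d}{dt}\int e&=\int Hw\cdot\D(H-\check H)-\int(H-H^0)\check H_t .
\end{align*}
Add these identities, substitute $\check H_t=r_2-\D\cdot(\check Hw^0)$, and integrate by parts. For $\mathcal E=\int(\frac12H|w-w^0|^2+e)$ we get
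$$
 \frac{d\mathcal E}{dt}=\int H(w-w^0)\cdot\big(f-r_1-(w-w^0)\cdot\D w^0\big)-\int\big(e\,\D\cdot w^0+Hr_2\big)\ls C\mathcal E+C\sup|f|^2 .
$$
Gronwall's inequality proves the estimate. If its right side vanishes, then $X$ and $X^0$ are both flows of $w^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LIMIT}]
\emph{Step 1: The lifespan.}
It is enough to show that every sequence $\eps\to0$ has a subsequence along which the solutions exist on $[0,T_*]$, have bounded size, and satisfy $x'\to X^0$. Let $m=4k+8$ and $L=L(m)$. For $K$ large and $\eps$ small, the proof of Theorem \ref{MAIN} gives functions $U^\eps$, bounded in $C^{m+L+8}$ on a fixed interval $[-T_0,T_1]$ with $T_1\ls T_*$, which solve the problem for $t\gs0$. Along a subsequence, $U^\eps$, $\Upsilon$ and $\curl\Upsilon$ converge in $C^{m+L+7}$. Denote the limits by $U^0=(X,\ell,\psi,\mu)$, $\Upsilon^0$ and $\Xi$. Letting $\eps\to0$ in \eqref{Phi}, we find for $0\ls t\ls T_1$ that
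\begin{subequations}\label{lim}
\begin{gather}
 \ell^n\det\D X=1,\qquad \dot\ell'\cdot\D_iX-\D_i\dot X\cdot\ell'=\Xi_i,\qquad \mu=\ell'\cdot\dot X-\Upsilon^0_n,\label{lim1}\\
 \dot\psi=\tfrac12|\dot X|^2-b(X)-h/\det\D X,\label{lim2}\\
 \D_iX\cdot\dot X-\D_i\psi=\Upsilon^0_i .\label{lim3}
\end{gather}
\end{subequations}
Given \eqref{lim2}, the time derivative of \eqref{lim3} is
$$
 \D_iX\cdot\ddot X+\D_i\big(b(X)+h/\det\D X\big)=0,
$$
which is the second equation in \eqref{sw}. Since $d_\eps\to0$, Lemma \ref{lem.rel} shows that $X=X^0$ on $[0,T_1]$.

We continue $U^0$ to $[0,T_*]$ by taking $X=X^0$ and solving \eqref{lim1}--\eqref{lim2}, which are linear algebraic or ordinary differential equations for $\ell,\mu,\psi$. Then \eqref{lim3} persists. Let $\chi_1(t)$ be a cutoff equal to $1$ for $t\ls T_1/2$ and to $0$ for $t\gs T_1$, and set
$$
 U_0=\chi_1U^\eps+(1-\chi_1)U^0 .
$$
These functions are bounded in $|\cdot|_{m+L}$. The residual $\Psi(U_0)$ vanishes for $t\ls T_1/2$ and tends to zero uniformly. On $[0,T_*]$ we have $\rho\to1$ and $a\to1/\det\D X^0$, so $U_0$ is $(c,\kappa)$-admissible with $c,\kappa$ independent of $\eps$. Also $\omega\to0$.

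Lemma \ref{lem.NM} now gives zeros of $\Phi$ on $[0,T_*]$ that converge to $U^0$ in $C^{k+1}$. Lemma \ref{lem.back} applies to them for small $\eps$. They are unique by Step 2 in the proof of Theorem \ref{MAIN}.

\emph{Step 2: The error estimate.}
Below, $O(\eps^l)$ holds together with as many derivatives as we use, and we use fewer than ten. Let $\zeta=b+H^\eps$. Its derivatives are bounded, because $\zeta(t,x')=z$ at $\sigma=1$. Put
$$
 \pi=p+z-\zeta(t,x'),\qquad \mathcal F=\ddot x'+(\D\zeta)(t,x').
$$
Then $\pi=0$ at $\sigma=1$, and \eqref{mom} becomes
$$
 \D_\sigma\pi=-\eps h\,\mathcal F\cdot\ell'-\eps^2\ddot z\,\D_\sigma z,\qquad
 \D_i\pi=-\mathcal F\cdot\D_ix'-\eps^2\ddot z\,\D_iz .
$$
The first equation gives $\pi=O(\eps)$, and the second then gives $\mathcal F=O(\eps)$. Repeating the argument, we get $\pi=O(\eps^2)$ and $\mathcal F=O(\eps^2)$.

Write $x'=\bar X+\tilde x$ with $\bar X=\int_0^1x'd\sigma$. Then $\tilde x=O(\eps)$ has mean zero in $\sigma$ and vanishes on $\D D$. For $0\ls\tau\ls1$, the maps $\bar X+\tau\tilde x(\cdot,\sigma)$ are thus diffeomorphisms of $\overline D$ onto the same set $\overline{D_t}$. By incompressibility,
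$$
 H^\eps=\int_0^1H[x'(\cdot,\sigma)]\,d\sigma,\qquad q^\eps=\int_0^1(Hw)[x'(\cdot,\sigma)]\,d\sigma .
$$
Expand these integrands and $\mathcal F$ in $\tau$. The terms linear in $\tilde x$ have mean zero, so
$$
 H^\eps=H[\bar X]+O(\eps^2),\qquad q^\eps=(Hw)[\bar X]+O(\eps^2),\qquad \ddot{\bar X}+(\D\zeta)(t,\bar X)=O(\eps^2).
$$
Hence $\bar X$ satisfies the hypotheses of Lemma \ref{lem.rel} with $f=O(\eps^2)$ and initial error $d_\eps$. Since $Hw-H^0w^0=H(w-w^0)+(H-H^0)w^0$, this proves \eqref{rate}.
\end{proof}

\appendix

\section{Interpolation and Smoothing Operators}

We record here the properties of the norms used above; compare \cite{Al}. For $k$ divisible by $4$, the norm $|\cdot|_k$ controls $W^{k/4,\infty}$ and is controlled by $C^k$. Hardy's inequality gives $\norm f_{L^2(Q)}\ls C(\norm f+\norm{\D_yf})$, and $H^2(Q)\subset L^\infty(Q)$. Therefore
\begin{equation}\label{embed}
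 |f|_k\ls C\sup_t\norm f_{k+12}.
\end{equation}

\begin{lemma}\label{lem.interp}
Let $k_0<k_1$ be multiples of $4$, and let $k=(1-\tau)k_0+\tau k_1$ be an integer with $0\ls\tau\ls1$. Then $|f|_k\ls C|f|_{k_0}^{1-\tau}|f|_{k_1}^\tau$.
\end{lemma}

\begin{proof}
Let $N(\nu,l)$ be the largest $L^\infty$ norm obtained by applying to $f$ at most $\nu$ derivatives in $(y,\sigma)$, followed by at most $l$ fields $Z$. Near $\D D$, the $Z$ are equivalent to the coordinate derivatives in $(t,\log r,s)$. The Landau--Kolmogorov inequalities thus show that $N(\nu,\cdot)$ and $N(\cdot,0)$ are logarithmically convex up to constants. Let $4\nu+l=k$. If $4\nu\ls k_0$, interpolate $N(\nu,l)$ between $l=k_0-4\nu$ and $l=k_1-4\nu$. Otherwise, first interpolate $N(\nu,0)$ between $\nu=k_0/4$ and $\nu=k_1/4$, and then interpolate $N(\nu,l)$ between $l=0$ and $l=k_1-4\nu$. In both cases the exponent of $|f|_{k_1}$ is $\tau$.
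\end{proof}

\begin{lemma}\label{lem.smooth}
Fix an upper bound for the indices. For large $\theta$ there are operators $S_\theta$, with smooth values, which use only earlier times, preserve independence of $\sigma$, and satisfy
$$
 |S_\theta f|_{k+l}\ls C\theta^l|f|_k,\qquad |f-S_\theta f|_8\ls C\theta^{8-k/4}|f|_k ,
$$
the latter for $k\gs32$ divisible by $4$.
\end{lemma}

\begin{proof}
Use a partition of unity and coordinates in which $\overline Q$ is a product of lines and half-lines, with $r$ as a coordinate near $\D D$. In each variable $r_*$ apply
$$
 f\mapsto\int\varrho(\vartheta)f(r_*+\vartheta/\theta)\,d\vartheta ,
$$
where $\varrho\in C_c^\infty$ has integral $1$ and enough vanishing moments. Choose its support so that only interior points and earlier times are sampled. Functions independent of $\sigma$ are smoothed in $(t,y)$ only. Causal functions are extended by zero to the past, and for the coefficients in Theorem \ref{thm.lin} only times near $[0,T]$ matter.

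These averages commute with coordinate derivatives. The commutator of the average in $r$ with $r\D_r$ is the average with kernel $(\vartheta\varrho)'$. So $S_\theta$ is bounded for every $|\cdot|_k$. A derivative of weight $k+l$ has weight at most $k$ after at most $l$ factors are removed, and each of these factors costs $\theta$ when it is placed on the kernel. This proves the first bound. The second is the usual approximation estimate from $W^{k/4,\infty}$ to $W^{8,\infty}$.
\end{proof}

\end{document}
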